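\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\C{\mathbb{C}}
\def\CC{\mathcal{C}}
\def\LL{\mathcal{L}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Top}{\mathrm{top}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\ext}{{\textstyle\bigwedge^2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
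\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\title[Twisted signatures and satellite operators]{Twisted signatures and the non-additivity of satellite operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hedden conjectured that the only homomorphisms of the knot concordance group induced by satellite operators are the zero map, the identity and reversal.
We prove this conjecture, in both the smooth and the topological category, for every winding number other than $0$ and $\pm1$.
In fact, every operator of winding number $|w|\geq 2$ sends the positive multiples of some knot to a linearly independent set.
Both statements follow from a general restriction on slice connected sums of satellite knots.
The obstruction is a twisted signature, associated to a representation of a finite Heisenberg group in which longitudes act by non-trivial scalars.
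\end{abstract}

\maketitle

\section{Introduction}

Many concordance invariants obey a satellite formula, which writes the invariant of a satellite knot as a contribution of the pattern plus contributions of the companion.
This is so for the Levine--Tristram signature~\cite{LitherlandIterated}, the Blanchfield form~\cite{LivingstonMelvin} and the Casson--Gordon invariants~\cite{LitherlandCobordism}.
Borodzik, Conway and Politarczyk established such a formula for twisted Blanchfield forms and twisted signatures~\cite{BCP}.

All of these formulas concern representations that are trivial on the longitude of the companion.
In this article we study twisted signatures for which this longitude acts by a non-trivial scalar.
They turn out not to be additive in the companion, and this has consequences for the way satellite operators act on concordance.
We begin with these consequences.

\subsection{Satellite operators and knot concordance}

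A \emph{pattern} is an oriented link $L=P\cup\eta$ in $S^3$ in which $\eta$ is unknotted, and its \emph{winding number} is $w=\lk(P,\eta)$.
Given a knot~$K$, the satellite $P(K)$ is obtained by replacing a tubular neighborhood of $\eta$ with the exterior of $K$, so that the meridian and longitude of $\eta$ are identified with the longitude and meridian of $K$.
The operator $K\mapsto P(K)$ descends to a self-map of the smooth concordance group $\CC$ and of the topological concordance group $\CC^{\Top}$.
When $P(U)$ is slice, where $U$ is the unknot, it induces a homomorphism of the algebraic concordance group.
The following conjecture, recorded in~\cite{HeddenPinzon,Miller}, predicts that this almost never happens geometrically.

\begin{conjecture}[Hedden]
\label{conj:Hedden}
If a satellite operator induces a homomorphism of the concordance group, then this homomorphism is the zero map, the identity, or the map $K\mapsto K^r$ given by reversal.
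\end{conjecture}

The signature formula shows that an operator inducing one of these three maps has winding number $0$ or $\pm1$.
For $|w|\geq 2$, the conjecture therefore says that $P$ is never a homomorphism.

In the smooth category, Whitehead doubling, the $(w,1)$-cables with $w\geq2$ and the Mazur pattern are known not to be homomorphisms~\cite{Gompf,HeddenCabling,ALevine}.
Lidman, Miller and Pinz\'on-Caicedo used Heegaard Floer homology to obtain an obstruction from the linking numbers of the lifts of $\eta$ to branched covers of $P(U)$~\cite{LidmanMillerPinzon}; see also~\cite{CahnKjuchukova}.
With this obstruction, Johanningsmeier, Kim and Miller proved the smooth conjecture when $w$ is even but not divisible by $8$~\cite{JohanningsmeierKimMiller}.
In the topological category, Miller used Casson--Gordon signatures to rule out patterns for which the lifts of $\eta$ generate the non-trivial first homology of a suitable branched cover of $P(U)$~\cite{Miller}.
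Her criterion does not apply when $P(U)$ is unknotted.
As far as we know, the smooth conjecture was open for every odd winding number, and the topological conjecture for every winding number.

Our first result settles all winding numbers other than $0$ and $\pm1$, in both categories.
Write $\CC^{\Top}_\Q$ for the quotient of $\CC^{\Top}$ by the knots that bound a locally flat disc in a rational homology $4$-ball, and write $nK$ for the connected sum of $n$ copies of $K$.

\begin{theorem}
\label{thm:Hedden}
Let $P$ be a pattern of winding number $w$ with $|w|\geq 2$.
There is a knot $K$ such that
$$P(K),\ P(2K),\ P(3K),\ \ldots$$
are linearly independent in $\CC^{\Top}_\Q$.
In particular, $P$ does not induce a homomorphism of $\CC$, of $\CC^{\Top}$ or of $\CC^{\Top}_\Q$.
One can take for $K$ the torus knot $T(2,r)$, where $r$ is any sufficiently large prime.
\end{theorem}

Thus every such operator is \emph{rank-expanding} in the sense of Dai, Hedden, Mallick and Stoffregen~\cite{DHMS}.
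They produced rank-expanding operators on $\CC$, and Livingston produced some on $\CC^{\Top}$~\cite{LivingstonRank}.

For the remaining winding numbers we do not prove Conjecture~\ref{conj:Hedden}, but only a weak form of it.
Recall that the stable $4$-genus of a knot is $g_{\st}(K)=\lim_{n\to\infty} g_4(nK)/n$~\cite{LivingstonStable}.
The classes with $g_{\st}=0$ form a subgroup, which contains the torsion subgroup.

\begin{corollary}
\label{cor:Stable}
In either category, a homomorphism of the concordance group that is induced by a satellite operator agrees with the zero map, the identity or reversal modulo classes of vanishing stable $4$-genus.
\end{corollary}

\subsection{Slice sums of satellite knots}

Theorem~\ref{thm:Hedden} is a special case of a statement in which the pattern is allowed to vary.
For a knot $J$ and $\omega\in S^1$, let $j_J(\omega)\in\Z$ be half the jump at $\omega$ of the Levine--Tristram signature function of $J$.
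Given a non-zero symmetric Laurent polynomial $\Delta\in\Z[t^{\pm1}]$, write $j_J^\Delta$ for the restriction of $j_J$ to $\{\omega\in S^1\mid \Delta(\omega)\neq0\}$.

If $J_1\#\cdots\#J_n$ is slice, then the functions $j_{J_i}$ add up to zero.
The main theorem of this paper shows that, for satellites, each of them must be cancelled by a single other one.

\begin{theorem}
\label{thm:Main}
For $i=1,\ldots,n$, let $J_i=P_i(K_i)$ be a satellite knot of winding number $w_i$ with $|w_i|\geq2$.
Let $\Delta\in\Z[t^{\pm1}]$ be a non-zero symmetric polynomial that is divisible by the Alexander polynomial of each $P_i(U)$.
Assume that $J_1\#\cdots\#J_n$ bounds a locally flat disc in a rational homology $4$-ball.
Then for every index $i$ with $j^\Delta_{J_i}\neq0$, there is an index $i'$ such that
$$j^\Delta_{J_{i'}}=-j^\Delta_{J_i}.$$
\end{theorem}

\begin{corollary}
\label{cor:Independent}
Let $\mathcal{S}$ be a family of satellite knots whose winding numbers have absolute value at least $2$.
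Let $\Delta$ be a non-zero symmetric polynomial divisible by $\Delta_{P(U)}$ for each pattern $P$ that occurs.
If the functions $j_J^\Delta$, for $J\in\mathcal{S}$, are non-zero and pairwise distinct up to sign, then $\mathcal{S}$ is linearly independent in $\CC^{\Top}_\Q$.
\end{corollary}

The functions $j^\Delta_J$ are only required to be distinct, and not to be linearly independent.
For instance, fix $w\geq2$ and let $K$ range over all non-trivial connected sums of positive torus knots.
These knots have non-zero and pairwise distinct jump functions up to sign~\cite{LitherlandIterated}, so their $(w,1)$-cables are linearly independent.
By contrast, every knot of the form $(K\#K')_{w,1}\#-K_{w,1}\#-K'_{w,1}$ is algebraically slice.
Other algebraically slice combinations of cables were shown not to be slice in~\cite{HeddenKirkLivingston,ConwayKimPolitarczyk}, by metabelian methods that exploit the homology of the branched covers of $P(U)$.

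\begin{remark}
\label{rem:Sharp}
The hypotheses cannot simply be dropped.
The identity pattern shows that $|w_i|=1$ must be excluded.
The roots of $\Delta$ must be discarded because every knot is of the form $P(U)$ for some pattern of winding number $2$.
Finally, let $P$ be the closure of the $3$-braid $\sigma_1\sigma_2^{-1}$.
This braid is conjugate to its inverse, so $P(-K)=-P(K)$ for all $K$, and the words ``up to sign'' are needed.
\end{remark}

\subsection{Twisted signatures that detect longitudes}

We outline the proof of Theorem~\ref{thm:Main}.
The $0$-framed surgery on $J_1\#\cdots\#J_n$ is the union of the companion exteriors, the exteriors of the links $P_i\cup\eta_i$, and a product $\Sigma\times S^1$.
Here $\Sigma$ is a planar surface bounded by the longitudes of the $J_i$.

The longitude of $J_i$ is a product of commutators, so it defines a tensor $\Omega_i$ in the exterior square of the Alexander module of the slice disc exterior.
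This tensor remembers $j^\Delta_{J_i}$.
For a large prime $p$ and a linear functional $\chi$ with values in $\F_p$, we build a unitary representation of the slice disc group in which this longitude acts by the scalar $\exp(2\pi\sqrt{-1}\,x_i/p)$, where $x_i=\chi(\Omega_i)$.

The resulting twisted signature vanishes, and it is a sum of contributions of the pieces.
We cannot compute the contribution of a companion.
However, it is invariant under rotation by $w_i$-th roots of unity, and so it can be filtered out; this is where $|w_i|\geq2$ is needed.
After normalisation, the $i$-th pattern contributes an integer $f_i(x_i)$ that depends on $\chi$ only through $x_i$.
The planar piece contributes a sum of values of the sawtooth function $\saw{\cdot}$.
We are left with the identity
\begin{equation}
\label{eq:IdentityIntro}
\sum_{i=1}^n\Big(f_i(x_i)+2\saw{x_i/p}\Big)=0.
\end{equation}
The individual terms are not integers unless $x_i=0$.
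Letting $\chi$ vary, we deduce that the non-zero tensors proportional to a given $\Omega_i$ must add up to zero, and the theorem follows.

Several of the ingredients are classical.
The signatures are twisted versions of Milnor's~\cite{Milnor,KirkLivingston}, and their additivity is Novikov's argument.
The use of $p$-groups goes back to Casson and Gordon~\cite{CassonGordon} and to J.~Levine~\cite{JLevine}.
The extension of nilpotent representations is in the spirit of Stallings' theorem~\cite{Stallings}.

\subsection*{Organisation}
Section~\ref{sec:Signatures} sets up twisted Milnor signatures and their gluing properties.
Section~\ref{sec:Heisenberg} constructs the tensors $\Omega_i$ and the representations.
Section~\ref{sec:Satellites} establishes~\eqref{eq:IdentityIntro} and deduces the results stated above.

\subsection*{Conventions}
Manifolds are topological, compact and oriented; in particular they have the homotopy type of finite complexes.
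The exterior of a knot or link $L$ is denoted $X_L$, the $0$-framed surgery on a knot $J$ is denoted $M_J$, and $-J$ is the reversed mirror image of $J$.
We write $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$.
The sawtooth function is $\saw{\theta}=\theta-\lfloor\theta\rfloor-\frac12$ for $\theta\notin\Z$, and $\saw{\theta}=0$ for $\theta\in\Z$.
We identify the group ring $\Z[S^1]$ with the finitely supported functions $S^1\to\Z$ under convolution $*$, and $\delta_\omega$ is the basis element corresponding to $\omega$.
If $t$ is an endomorphism of a finite-dimensional complex vector space $H$, then $H_\omega$ denotes its generalised $\omega$-eigenspace.

\section{Twisted Milnor signatures}
\label{sec:Signatures}

The signatures defined in Subsection~\ref{sub:Duality} play the role that the jumps of the twisted signature function play in~\cite{BCP}.
We use cup products rather than Blanchfield forms, because this makes the gluing formula of Subsection~\ref{sub:Gluing} elementary for arbitrary representations.
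Subsection~\ref{sub:Examples} contains the two computations that we need.

\subsection{Milnor duality}
\label{sub:Duality}

Consider a triple $(Y,\varphi,V)$, where $Y$ is a possibly disconnected $m$-manifold, $\varphi\in H^1(Y;\Z)$, and $V$ is a unitary local system of finite rank on $Y$.
Let $Y_\infty\to Y$ be the $\Z$-cover classified by $\varphi$.
Its deck transformation $t$ acts on $H^*(Y_\infty;V)$.
We call the triple \emph{acyclic} if $H^*(Y_\infty;V)$ is finite-dimensional, or equivalently if $H_*(Y;V\otimes\C(t))=0$.
By Poincar\'e duality over $\C(t)$, the cohomology groups of $(Y_\infty,\partial Y_\infty)$ and of $\partial Y_\infty$ are then finite-dimensional as well.

The following criterion is essentially~\cite[Lemma~4]{CassonGordon}.

\begin{lemma}
\label{lem:Acyclic}
Let $Y$ be connected, let $\varphi\neq0$, and let $V$ be given by a representation $\alpha\colon\pi_1(Y)\to U(d)$.
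If $H_*(Y_\infty;\F_p)$ is finite and $\alpha(\ker\varphi)$ is a finite $p$-group, then $(Y,\varphi,V)$ is acyclic.
\end{lemma}
\begin{proof}
Set $Q=\alpha(\ker\varphi)$, and let $\widetilde Y\to Y$ be the regular cover associated to $\ker\varphi\cap\ker\alpha$.
Its deck group is $Q\rtimes\Z$, and it is a regular $Q$-cover of a component of $Y_\infty$.
As $Q$ is a $p$-group, the module $\F_p[Q]$ has a finite filtration with trivial quotients.
Hence $H_*(\widetilde Y;\F_p)$ is finite.

The chain complex of $\widetilde Y$ is equivalent to a finite free complex over $\Z[\Z]=\Z[u^{\pm1}]$.
This complex is acyclic over $\F_p(u)$, and therefore over $\Q(u)$, since the rank of a matrix cannot increase under reduction modulo $p$.
So $H_*(\widetilde Y;\Q)$ is finite-dimensional.
The lemma follows because $V$ is trivial on the finite cover $\widetilde Y$ of each component of $Y_\infty$.
\end{proof}

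Lift a map $Y\to S^1$ representing $\varphi$ to a proper map $Y_\infty\to\R$, and pull back the generator of $H^1_c(\R)$.
The Poincar\'e dual of the result is a $t$-invariant class $[F]\in H_{m-1}(Y_\infty,\partial Y_\infty;\Z)$, which we call the \emph{level class}.
Its boundary is, up to sign, the level class of $\partial Y$.

For an acyclic triple, \emph{Milnor duality} states that the $t$-invariant sesquilinear pairing
\begin{equation}
\label{eq:Duality}
H^k(Y_\infty,\partial Y_\infty;V)\times H^{m-1-k}(Y_\infty;V)\to\C,\qquad (x,y)\mapsto\langle x\cup y,[F]\rangle
\end{equation}
is non-singular; see~\cite{Milnor}, and~\cite{KirkLivingston} for twisted coefficients.
Here the cup product uses the Hermitian metric of $V$.
Briefly, the cup product with the above class in $H^1_c$ is the connecting map $H^k\to H^{k+1}_c$ in the Mayer--Vietoris sequence of the two ends of $Y_\infty$.
The remaining terms of this sequence are the cohomology groups of $(Y,\partial Y)$ with coefficients in $V\otimes\C(\!(t^{\pm1})\!)$, which vanish by acyclicity.
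Poincar\'e duality then gives~\eqref{eq:Duality}.

\begin{definition}
\label{def:Signature}
Let $(Y,\varphi,V)$ be acyclic with $\dim Y=3$.
Its \emph{Milnor form} is the $t$-invariant Hermitian form
$$b(x,y)=\sqrt{-1}\,\langle x\cup y,[F]\rangle\qquad\text{on } H=H^1(Y_\infty,\partial Y_\infty;V).$$
Its \emph{twisted Milnor signature} is the element $j(Y,\varphi,V)\in\Z[S^1]$ whose value at $\omega$ is the signature of $b$ on $H_\omega$.
\end{definition}

The Milnor form is non-singular if $Y$ is closed, but it may be singular otherwise.
The signature is additive under disjoint unions in $Y$ and direct sums in $V$.

\subsection{Gluing and bounding}
\label{sub:Gluing}

We collect the formal properties of these signatures, starting with an observation from linear algebra.

\begin{lemma}
\label{lem:Coisotropic}
Let $b$ be a non-singular Hermitian form on a finite-dimensional space $H$, and let $t$ be an isometry of $b$.
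Let $H'$ be a finite-dimensional space with an automorphism $t$, and let $\rho\colon H'\to H$ be an equivariant linear map with $(\im\rho)^\perp\subset\im\rho$.
Then, for each $\omega\in S^1$, the signature of $\rho^*b$ on $H'_\omega$ equals the signature of $b$ on $H_\omega$.
\end{lemma}
\begin{proof}
As $|\omega|=1$, the space $H_\omega$ is orthogonal to the other generalised eigenspaces, and so $b$ is non-singular on it.
The subspace $S=\rho(H'_\omega)=H_\omega\cap\im\rho$ contains its orthogonal complement $S^\perp$ in $H_\omega$.
Hence $H_\omega$ is isometric to the sum of $S/S^\perp$ and a hyperbolic form.
On the other hand, $S/S^\perp$ is the quotient of $H'_\omega$ by the radical of $\rho^*b$.
\end{proof}

\begin{proposition}
\label{prop:Additivity}
Let $(Y,\varphi,V)$ be acyclic, where $Y$ is a closed $3$-manifold.
Let $T\subset Y$ be a disjoint union of tori, on each of which $\varphi$ is non-zero, and let $Y'$ be the result of cutting $Y$ along $T$.
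Then $(Y',\varphi,V)$ is acyclic and $j(Y,\varphi,V)=j(Y',\varphi,V)$.
\end{proposition}
\begin{proof}
The cover $T_\infty$ is a finite union of open annuli, so $Y'$ is acyclic by the Mayer--Vietoris sequence.
Consider
$$\rho\colon H^1(Y'_\infty,\partial Y'_\infty;V)=H^1(Y_\infty,T_\infty;V)\to H^1(Y_\infty;V).$$
For $y\in H^1(Y_\infty;V)$, the number $b(\rho(x),y)$ is $\sqrt{-1}$ times the pairing~\eqref{eq:Duality} of $x$ with the restriction of $y$ to $Y'_\infty$.
In particular, $\rho^*b$ is the Milnor form of $Y'$.
If $y$ is orthogonal to $\im\rho$, then by Milnor duality $y$ restricts to zero on $Y'_\infty$.
It then restricts to zero on $T_\infty$, and so lies in $\im\rho$.
Lemma~\ref{lem:Coisotropic} now applies.
\end{proof}

\begin{proposition}
\label{prop:Bounding}
Let $(W,\varphi,V)$ be acyclic, where $W$ is a $4$-manifold with boundary $Y$.
The image $I$ of $H^1(W_\infty;V)\to H^1(Y_\infty;V)$ satisfies $I=I^\perp$.
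In particular, $j(Y,\varphi,V)=0$.
\end{proposition}
\begin{proof}
For $x\in H^1(Y_\infty;V)$ and $y\in H^1(W_\infty;V)$, we have
$$\langle x\cup y|_{Y_\infty},[F_Y]\rangle=\pm\langle\delta x\cup y,[F_W]\rangle,$$
where $\delta$ is the connecting map of the pair $(W_\infty,Y_\infty)$.
By Milnor duality for $W$, it follows that $x\in I^\perp$ if and only if $\delta x=0$, that is, if and only if $x\in I$.
The last assertion follows from Lemma~\ref{lem:Coisotropic}, as $b$ vanishes on $I$.
\end{proof}

Next, we record the effect of changing $V$ or $\varphi$.
For $\kappa\in S^1$, let $\C_\kappa$ be the rank one local system with holonomy $g\mapsto\kappa^{\varphi(g)}$.
It is trivial on $Y_\infty$, and tensoring with it multiplies the action of $t$ by $\kappa^{\pm1}$.
The sign is a matter of convention and will play no role, so we take it to be $+$.
Thus
\begin{equation}
\label{eq:Twist}
j(Y,\varphi,V\otimes\C_\kappa)=\delta_\kappa*j(Y,\varphi,V).
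\end{equation}

\begin{lemma}
\label{lem:Multiple}
For an integer $c\geq1$, the triple $(Y,c\varphi,V)$ is acyclic if and only if $(Y,\varphi,V)$ is.
In this case, if $\dim Y=3$, then
$$j(Y,c\varphi,V)(\omega)=j(Y,\varphi,V)(\omega^c)\qquad\text{for all }\omega\in S^1.$$
\end{lemma}
\begin{proof}
The cover classified by $c\varphi$ consists of $c$ copies of the cover classified by $\varphi$.
These are permuted cyclically by $t$, and $t^c$ acts on each of them as its deck transformation $t_0$.
This gives the first assertion.

Let $(H,b)$ and $(H^0,b^0)$ be the Milnor forms of $c\varphi$ and $\varphi$, and let $\rho\colon H\to H^0$ be the restriction to one copy.
On $H_\omega$, the map $t$ is a polynomial in $t^c$.
Hence $H_\omega\cap\ker\rho$ is $t$-invariant, and therefore zero.
Counting dimensions, we see that $\rho\colon H_\omega\to H^0_{\omega^c}$ is an isomorphism.
It carries $t$ to $\omega\exp\big(\frac1c\log(\omega^{-c}t_0)\big)$, which is an isometry of $b^0$ because $\omega^{-c}t_0$ is a unipotent isometry.
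For $x,y\in H_\omega$, we thus have $b(x,y)=\sum_{k=0}^{c-1}b^0(\rho t^kx,\rho t^ky)=c\,b^0(\rho x,\rho y)$.
\end{proof}

\subsection{Two examples}
\label{sub:Examples}

\begin{example}
\label{ex:Knot}
Let $J$ be a knot, and let $\varphi_0\in H^1(X_J;\Z)$ take the value $1$ on the meridian.
Then $j(X_J,\varphi_0,\C)$ consists of the signatures of~\cite{Milnor}.
By a theorem of Matumoto~\cite{Matumoto}, it equals the jump function $j_J$ of the introduction, up to a universal sign that we absorb into the orientation conventions.
The function $j_J$ is additive under connected sum, satisfies $j_{-J}=-j_J$, and is supported on the roots of $\Delta_J$.
For a pattern of winding number $w\neq0$, Litherland's formula~\cite{LitherlandIterated} gives
\begin{equation}
\label{eq:Litherland}
j_{P(K)}(\omega)=j_{P(U)}(\omega)+j_K(\omega^{|w|}).
\end{equation}
\end{example}

\begin{example}
\label{ex:Planar}
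Let $\Sigma$ be a sphere with $n$ holes, and let $\LL$ be the rank one local system on $\Sigma$ with boundary holonomies $e(\theta_1),\ldots,e(\theta_n)$, whose product is $1$.
Pull $\LL$ back to $\Sigma\times S^1$, and let $\varphi_0$ be given by the projection to $S^1$.
Then $t$ acts trivially on cohomology, and the Milnor form is the twisted intersection form of $\Sigma$.
We have
\begin{equation}
\label{eq:Planar}
j(\Sigma\times S^1,\varphi_0,\LL)=\epsilon\Big(\sum_{i=1}^n2\saw{\theta_i}\Big)\delta_1,
\end{equation}
where the sign $\epsilon=\pm1$ depends only on the orientation conventions.

Indeed, filling in a hole with trivial holonomy changes neither side, and both sides vanish for the closed sphere.
We may therefore assume that $0<\theta_i<1$ for all $i$.
The form is then non-singular of type $\big(\sum\theta_i-1,\ \sum(1-\theta_i)-1\big)$, up to an overall sign~\cite[Corollary~2.21]{DeligneMostow}.
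\end{example}

\section{Heisenberg representations of slice disc groups}
\label{sec:Heisenberg}

In Subsection~\ref{sub:Tensors} we associate a tensor to each summand of a slice connected sum.
Subsection~\ref{sub:Lift} realises these tensors as central elements of a group that receives a homomorphism from the slice disc group.
Subsection~\ref{sub:Induced} constructs the representations.
No satellite structure is used in this section.

We fix the following notation.
The knot $J=J_1\#\cdots\#J_n$ bounds a locally flat disc in a rational homology $4$-ball, and $\Delta\in\Z[t^{\pm1}]$ is a non-zero symmetric polynomial.
The disc has a normal bundle~\cite[Section~9.3]{FreedmanQuinn}.
Its exterior $W$ has boundary $M=M_J$ and the rational homology of a circle, generated by the meridian $\mu$ of $J$.
Set $G=\pi_1(W)$, and let $\varphi\colon G\to\Z$ be the epimorphism with $c:=\varphi(\mu)>0$.
On $M$ we have $\varphi=c\varphi_0$, where $\varphi_0(\mu)=1$.

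Let $k$ be a field with $H_*(W;k)\cong H_*(S^1;k)$.
The Wang sequence shows that $t-1$ is surjective on the finitely generated $k[t^{\pm1}]$-modules $H_i(W_\infty;k)$ for $i\geq1$.
Hence $H_*(W_\infty;k)$ is finite-dimensional.
This applies to $k=\Q$, and to $k=\F_p$ for all but finitely many primes $p$.

Finally, recall the standard decomposition
\begin{equation}
\label{eq:SumDecomposition}
M=(\Sigma\times S^1)\cup X_{J_1}\cup\cdots\cup X_{J_n}.
\end{equation}
Here $\Sigma$ is a sphere with $n$ holes, the $S^1$ factor is the meridian, and the boundary circles of $\Sigma$ are the longitudes $\ell_1,\ldots,\ell_n$ of the knots $J_i$.

\subsection{Longitudes as tensors}
\label{sub:Tensors}

Let $B$ be the quotient of $H_1(W_\infty;\Q)$ by the submodule of elements that are killed by a power of $\Delta(t^c)$.
Thus $B$ is a finite-dimensional rational vector space on which $\Delta(t^c)$ acts invertibly.
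Its dual $B^*\otimes\C$ is the sum of the spaces $H^1(W_\infty;\C)_\xi$ with $\Delta(\xi^c)\neq0$.
An element $g\in\ker\varphi=\pi_1(W_\infty)$ has a class $[g]\in B$.

\begin{construction}
\label{cons:Tensor}
Choose a Seifert surface $F_i\subset X_{J_i}$, joined to the basepoint by a path.
Choose standard generators $a_1,b_1,\ldots,a_g,b_g$ of $\pi_1(F_i)$, so that $\ell_i=\prod_r[a_r,b_r]$.
These generators lie in $\ker\varphi$, and we set
$$\Theta_i=\sum_r[a_r]\wedge[b_r]\in\ext B,\qquad\Omega_i=\frac1c\sum_{k=0}^{c-1}t^k\Theta_i\in\ext B.$$
We view $\Omega_i$ as an alternating form on $B^*$.
It gives the Hermitian form $h_i(x,y)=\sqrt{-1}\,\Omega_i(x,\overline y)$ on $B^*\otimes\C$.
\end{construction}

The next lemma shows that this tensor determines $j^\Delta_{J_i}$.

\begin{lemma}
\label{lem:Tensor}
The tensor $\Theta_i$ is fixed by $t^c$, and $\Omega_i$ is fixed by $t$.
For $\xi\in S^1$ with $\Delta(\xi^c)\neq0$, the signature of $h_i$ on $(B^*\otimes\C)_\xi$ is $j_{J_i}(\xi^c)$.
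\end{lemma}
\begin{proof}
Let $X_{i,\infty}$ be the preimage of $X_{J_i}$ in $W_\infty$.
It consists of $c$ copies of the usual infinite cyclic cover.
Set $H_i=H^1(X_{i,\infty},\partial X_{i,\infty};\C)$.
The longitudes are null-homologous in these covers, so $H_i\cong H^1(X_{i,\infty};\C)$.
For the same reason,~\eqref{eq:SumDecomposition} gives an orthogonal decomposition $H^1(M_\infty;\C)=H_1\oplus\cdots\oplus H_n$.
Let $\rho_i\colon H^1(W_\infty;\C)\to H_i$ be the restriction map.

Let $\widetilde F_i\subset X_{i,\infty}$ be the lift of $F_i$ determined by the basing path.
For $x,y\in B^*$, the number $\Theta_i(x,y)$ is the evaluation of $\rho_i(x)\cup\rho_i(y)$ on $[\widetilde F_i]$.
Since $t^c[\widetilde F_i]=[\widetilde F_i]$ in $H_2(X_{i,\infty},\partial X_{i,\infty})$, the first two assertions follow.
The level class of $(X_{J_i},\varphi)$ is $\sum_{k=0}^{c-1}t^k[\widetilde F_i]$.
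Therefore $c\,h_i$ is the pull-back by $\rho_i$ of the Milnor form of $H_i$.

By Proposition~\ref{prop:Bounding}, the image $I$ of $H^1(W_\infty;\C)$ in $H_1\oplus\cdots\oplus H_n$ satisfies $I=I^\perp$.
If $z\in H_i$ is orthogonal to $\im\rho_i$, then $z\in I^\perp=I$, and so $z\in\im\rho_i$.
By Lemma~\ref{lem:Coisotropic}, the signature in question is $j(X_{J_i},c\varphi_0,\C)(\xi)$.
This equals $j_{J_i}(\xi^c)$ by Lemma~\ref{lem:Multiple} and Example~\ref{ex:Knot}.
\end{proof}

\begin{corollary}
\label{cor:Tensor}
If $j^\Delta_{J_i}\neq0$, then $\Omega_i\neq0$.
If $\Omega_{i'}$ is a negative multiple of $\Omega_i$, then $j^\Delta_{J_{i'}}=-j^\Delta_{J_i}$. \qed
\end{corollary}

\subsection{A nilpotent lift}
\label{sub:Lift}

Choosing an element of $\varphi^{-1}(1)$, we extend $g\mapsto[g]$ to a homomorphism $G\to B\rtimes\Z$ that lifts $\varphi$.
Choose also a basis of $B$.
There is an integer $d\geq1$ such that the matrices of $t^{\pm1}$ and $\Delta(t^c)^{-1}$, and the images of a finite generating set of $G$, have entries in $\Z[1/d]$.
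Let $B_0$ be the $\Z[1/d]$-span of the basis.
The homomorphism then takes values in $B_0\rtimes\Z$.

For the rest of this section, $p$ is a prime that does not divide $2cd$ and satisfies $H_*(W;\F_p)\cong H_*(S^1;\F_p)$.
Setting $B_p=B_0/pB_0$, we obtain a homomorphism
$$\overline\psi\colon G\to B_p\rtimes\Z.$$
The polynomial $\Delta(t^c)$ acts invertibly on $B_p$.
The tensors $\Theta_i$ and $\Omega_i$ have reductions in $\ext B_p$, which we denote by the same symbols.

\begin{construction}
\label{cons:Heisenberg}
Let $C\subset\ext B_p$ be the largest subspace on which $t-1$ is nilpotent, and let $\pr\colon\ext B_p\to C$ be the $t$-equivariant projection.
Define a finite $p$-group $Q=B_p\times C$ by the law
$$(b,z)(b',z')=\big(b+b',\ z+z'+\tfrac12\pr(b\wedge b')\big).$$
The subgroup $C$ is central in $Q$, and the commutator of $(b,z)$ and $(b',z')$ is $\pr(b\wedge b')\in C$.
The element $t$ acts on $Q$ by an automorphism.
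We set $\Gamma=Q\rtimes\Z$ and write $\varphi\colon\Gamma\to\Z$ for the projection.
The fixed subspace $C^t\subset C$ is central in $\Gamma$, and it contains each $\Omega_i$.
\end{construction}

A unipotent automorphism of an $\F_p$-vector space has order a power of $p$.
We will use this twice, in the following form:
\begin{equation}
\label{eq:Unipotent}
\text{if $z\in C$ is fixed by $t^k$ and $p\nmid k$, then $z\in C^t$.}
\end{equation}

\begin{proposition}
\label{prop:Lift}
The homomorphism $\overline\psi$ lifts to a homomorphism $\psi\colon G\to\Gamma$.
It satisfies $\psi(\ell_i)=\Omega_i\in C^t$ for $i=1,\ldots,n$.
\end{proposition}
\begin{proof}
The group $\Gamma$ is an extension of $B_p\rtimes\Z$ by the abelian group $C$, on which it acts through $\varphi$.
The obstruction to lifting $\overline\psi$ lies in $H^2(G;C)$, and this group injects into $H^2(W;C)$.
Since $t$ is unipotent on $C$, this module has a filtration whose quotients are the trivial module $\F_p$.
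As $H^2(W;\F_p)=0$, we get $H^2(W;C)=0$, and a lift exists.

The formula for commutators in $Q$ gives $\psi(\ell_i)=\pr(\Theta_i)$.
This element is fixed by $t^c$, hence by $t$ according to~\eqref{eq:Unipotent}.
Therefore $\pr(\Theta_i)=\pr(\Omega_i)=\Omega_i$.
\end{proof}

\subsection{Induced representations}
\label{sub:Induced}

Set $\tau=\psi(\mu)$.
As $\varphi(\tau)=c\neq0$, the subgroup $A=C^t\times\langle\tau\rangle$ has finite index in $\Gamma$.
Given $\chi\in\Hom(C^t,\F_p)$, let $\alpha_\chi$ be the unitary representation of $\Gamma$ induced from the character
$$A\to S^1,\qquad z\tau^k\mapsto e(\chi(z)/p).$$
Let $V_\chi$ be the local system on $W$ given by $\alpha_\chi\circ\psi$.

\begin{proposition}
\label{prop:Representation}
The following assertions hold:
\begin{enumerate}
\item Each $z\in C^t$ acts under $\alpha_\chi$ by the scalar $e(\chi(z)/p)$.
\item There is an integer $a\geq0$ such that $\tr\alpha_\chi(\tau^k)>0$ for every $k\in p^a\Z$.
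\item The triple $(M,\varphi_0,V_\chi)$ is acyclic, and $j(M,\varphi_0,V_\chi)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first assertion holds because $C^t$ is central.

For the second, note that the centre of $\Gamma$ has finite index, since it contains a non-trivial power of $t$.
Write the order of $\tau$ modulo the centre as $p^ar$ with $p\nmid r$, and let $k\in p^a\Z$.
The trace of $\alpha_\chi(\tau^k)$ is the sum, over the cosets $\gamma A$ with $\gamma^{-1}\tau^k\gamma\in A$, of the value of the inducing character at $\gamma^{-1}\tau^k\gamma$.
For such a coset, applying $\varphi$ shows that $\gamma^{-1}\tau^k\gamma=z\tau^k$ with $z\in C^t$.
As $\tau^{kr}$ is central, raising this equation to the $r$-th power gives $z^r=1$, and so $z=1$.
Every term of the sum therefore equals $1$, and the trivial coset contributes a term.

For the third assertion, observe that $\psi(\ker\varphi)\subset Q$ is a finite $p$-group and that $H_*(W_\infty;\F_p)$ is finite.
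By Lemma~\ref{lem:Acyclic}, the triple $(W,\varphi,V_\chi)$ is acyclic.
Proposition~\ref{prop:Bounding} gives $j(M,c\varphi_0,V_\chi)=0$, and we conclude by Lemma~\ref{lem:Multiple}.
\end{proof}

\section{Twisted signatures of sums of satellite knots}
\label{sec:Satellites}

We keep the notation of Section~\ref{sec:Heisenberg}.
In Subsections~\ref{sub:Pattern}--\ref{sub:ProofMain}, we also assume the hypotheses of Theorem~\ref{thm:Main}.
Thus $J_i=P_i(K_i)$ for a pattern $L_i=P_i\cup\eta_i$ of winding number $w_i$ with $|w_i|\geq2$, and $\Delta_{P_i(U)}$ divides $\Delta$.
We further require that $p$ does not divide $w_1\cdots w_n$.
Subsection~\ref{sub:Applications} contains the proofs of the remaining statements from the introduction.

\subsection{The restriction to a pattern}
\label{sub:Pattern}

The exterior of $J_i$ is the union of $X_{L_i}$ and $X_{K_i}$ along a torus.
The group $H_1(X_{L_i})\cong\Z^2$ is generated by the meridians $\mu_i$ of $P_i$ and $\mu_{\eta_i}$ of $\eta_i$.
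We have $\varphi_0(\mu_i)=1$ and $\varphi_0(\mu_{\eta_i})=0$.
In $X_{L_i}$, the longitude $\ell_i$ is homologous to $w_i\mu_{\eta_i}$, and the longitude of $\eta_i$ is homologous to $w_i\mu_i$.

The next lemma is the reason for discarding the roots of $\Delta$.

\begin{lemma}
\label{lem:Pattern}
The element $z_i=\psi(\mu_{\eta_i})$ lies in $C^t$ and satisfies $w_iz_i=\Omega_i$.
The group $\psi(\pi_1(X_{L_i}))$ is abelian, and it is generated by $z_i$ and $\psi(\mu_i)$.
\end{lemma}
\begin{proof}
The curve $\mu_{\eta_i}$ is the longitude of $K_i$, which lies in the second derived subgroup of $\pi_1(X_{K_i})$.
It is therefore killed by $\overline\psi$, whose target is metabelian.
So $z_i\in C$.
Moreover, $z_i$ commutes with the image of the longitude of $\eta_i$, which acts on $C$ as $t^{cw_i}$.
By~\eqref{eq:Unipotent}, we get $z_i\in C^t$.

Since $\overline\psi$ kills $\mu_{\eta_i}$, its restriction to $\pi_1(X_{L_i})$ factors through the group of the knot $P_i(U)$.
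The commutator subgroup of this group maps to $B_p$ through the Alexander module of $P_i(U)$, and the meridian acts on $B_p$ as $t^c$.
The image of the commutator subgroup is thus annihilated by $\Delta(t^c)$.
As $\Delta(t^c)$ is invertible on $B_p$, this image is trivial.

It follows that $\psi(\pi_1(X_{L_i}))$ is contained in $C\rtimes\langle\psi(\mu_i)\rangle$.
This group is nilpotent, because $t$ is unipotent on $C$.
A nilpotent group is generated by any set that generates its abelianisation, so $\psi(\pi_1(X_{L_i}))$ is generated by $\psi(\mu_i)$ and the central element $z_i$.
In particular it is abelian, and Proposition~\ref{prop:Lift} gives $\Omega_i=\psi(\ell_i)=w_iz_i$.
\end{proof}

For $x\in\F_p$, let $\LL_{i,x}$ be the rank one local system on $X_{L_i}$ with holonomy $1$ on $\mu_i$ and $e(y/p)$ on $\mu_{\eta_i}$, where $y=w_i^{-1}x\in\F_p$.
The exterior of $P_i(U)$ is the union of $X_{L_i}$ and a solid torus, on whose core $\varphi_0$ is non-zero.
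By the Mayer--Vietoris sequence, the infinite cyclic cover of $X_{L_i}$ has finite homology over $\F_p$.
Lemma~\ref{lem:Acyclic} shows that $(X_{L_i},\varphi_0,\LL_{i,x})$ is acyclic, and we set
$$D_i(x)=j(X_{L_i},\varphi_0,\LL_{i,x})\in\Z[S^1].$$
We will not need to compute $D_i(x)$.
What matters is that it has integer coefficients and depends only on the pattern and on $x$.

\subsection{The signature identity}
\label{sub:Identity}

We now prove the identity~\eqref{eq:IdentityIntro} announced in the introduction.

\begin{theorem}
\label{thm:Identity}
There are functions $f_1,\ldots,f_n\colon\F_p\to\Z$ with the following property.
For every $\chi\in\Hom(C^t,\F_p)$, the elements $x_i=\chi(\Omega_i)$ satisfy
$$\sum_{i=1}^n\Big(f_i(x_i)+2\saw{x_i/p}\Big)=0.$$
\end{theorem}
\begin{proof}
We first define the $f_i$.
Consider the element
$$\nu=\prod_q\big(\delta_1-\delta_{e(1/q)}\big)\in\Z[S^1],$$
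where the product is the convolution over the distinct primes $q$ that divide $w_1\cdots w_n$.
Let $R_p\subset S^1$ be the group of roots of unity of $p$-power order, and define a homomorphism
$$\Phi\colon\Z[S^1]\to\Z,\qquad\Phi(D)=\sum_{\omega\in R_p}(\nu*D)(\omega).$$
When $\nu$ is expanded, every term other than $\delta_1$ is supported at a non-trivial root of unity of order prime to $p$.
Hence $\Phi(\delta_1)=1$.
We set $f_i(x)=\epsilon\,\Phi(D_i(x))$, where the sign $\epsilon$ is specified in~\eqref{eq:PlanarTerm} below and does not depend on $\chi$.

Now fix $\chi$, and write $V=V_\chi$.
Let $m=\sum_\kappa\delta_\kappa$, where $\kappa$ runs over the eigenvalues of $\alpha_\chi(\tau)$, counted with multiplicity.
Cut $M$ into the pieces $\Sigma\times S^1$, $X_{L_i}$ and $X_{K_i}$.
The class $\varphi_0$ is non-zero on each of the cutting tori.
By Propositions~\ref{prop:Additivity} and~\ref{prop:Representation}, the pieces are acyclic and their signatures add up to zero.
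We examine them in turn, keeping in mind that the meridians $\mu_i$ are all conjugate to $\mu$.

\emph{The planar piece.}
The longitude $\ell_i$ acts on $V$ by the scalar $e(x_i/p)$, and the $S^1$ factor acts by a conjugate of $\alpha_\chi(\tau)$.
Thus $V$ restricts to $\bigoplus_\kappa\LL\otimes\C_\kappa$, with $\LL$ as in Example~\ref{ex:Planar}.
By~\eqref{eq:Twist} and~\eqref{eq:Planar},
\begin{equation}
\label{eq:PlanarTerm}
j(\Sigma\times S^1,\varphi_0,V)=\epsilon\,s\,m,\qquad\text{where } s=\sum_{i=1}^n2\saw{x_i/p}\in\Z,
\end{equation}
and the sign $\epsilon=\pm1$ depends only on the orientation conventions.

\emph{The patterns.}
By Lemma~\ref{lem:Pattern}, the restriction of $V$ to $X_{L_i}$ is $\bigoplus_\kappa\LL_{i,x_i}\otimes\C_\kappa$.
By~\eqref{eq:Twist},
$$j(X_{L_i},\varphi_0,V)=m*D_i(x_i).$$

\emph{The companions.}
The restriction of $\varphi_0$ to $X_{K_i}$ is divisible by $w_i$.
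By Lemma~\ref{lem:Multiple}, the function $E_i=j(X_{K_i},\varphi_0,V)$ is invariant under rotation by $|w_i|$-th roots of unity.
Since $|w_i|\geq2$, some prime $q$ divides $w_i$, and $(\delta_1-\delta_{e(1/q)})*E_i=0$.
Hence $\nu*E_i=0$.

Set $D=\epsilon s\,\delta_1+\sum_iD_i(x_i)$.
Adding the three kinds of contributions, we get $m*D+\sum_iE_i=0$.
Multiplying by $\nu$ removes the companions:
\begin{equation}
\label{eq:Convolution}
m*\nu*D=0.
\end{equation}

It remains to remove the factor $m$.
For $k\in\Z$, the assignment $\delta_\omega\mapsto\omega^k$ defines a ring homomorphism $\Z[S^1]\to\C$, which sends $m$ to $\tr\alpha_\chi(\tau^k)$.
By Proposition~\ref{prop:Representation}, this trace is non-zero for $k\in p^a\Z$.
So~\eqref{eq:Convolution} implies that
$$\sum_{\omega\in S^1}(\nu*D)(\omega)\,\big(\omega^{p^a}\big)^l=0\qquad\text{for all }l\in\Z.$$
The functions $l\mapsto\xi^l$, for $\xi\in S^1$, are linearly independent.
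Consequently the sum of $\nu*D$ over each fibre of the map $\omega\mapsto\omega^{p^a}$ is zero.
As $R_p$ is a union of such fibres, we obtain $\Phi(D)=0$.
This reads $\epsilon s+\sum_i\Phi(D_i(x_i))=0$, and multiplying by $\epsilon$ gives the required identity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}
\label{sub:ProofMain}

The identity of Theorem~\ref{thm:Identity} holds for every $\chi$.
We exploit this by averaging.

\begin{proposition}
\label{prop:Proportional}
Let $\Omega\in\ext B$ be one of the tensors $\Omega_i$, and assume that $\Omega\neq0$.
Let $I$ be the set of indices $i$ such that $\Omega_i=r_i\Omega$ for some non-zero $r_i\in\Q$.
Then $\sum_{i\in I}r_i=0$.
\end{proposition}
\begin{proof}
If $i\notin I$, then either $\Omega_i=0$, or $\Omega_i$ and $\Omega$ are linearly independent over $\Q$.
So far we have excluded only finitely many primes $p$.
We may therefore choose $p$ so that, in addition:
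\begin{itemize}
\item the tensor $\Omega$ is non-zero modulo $p$, and the independent pairs $\Omega_i,\Omega$ remain independent modulo $p$;
\item each $r_i$ is a unit at $p$, and so is $\sum_{i\in I}r_i$ if it is non-zero.
\end{itemize}

Fix $x\in\F_p$, and average the identity of Theorem~\ref{thm:Identity} over all $\chi$ with $\chi(\Omega)=x$.
For $i\in I$, we have $x_i=r_ix$.
For $i\notin I$, either $x_i$ is always zero, or it takes each value in $\F_p$ equally often.
In both cases the average of the $i$-th term does not depend on $x$.
Hence the function
$$h(x)=\sum_{i\in I}\Big(f_i(r_ix)+2\saw{r_ix/p}\Big)$$
is constant on $\F_p$; here $r_ix$ is computed in $\F_p$.

Since $h(0)$ is an integer, so is $h(1)$.
For every integer $y$, we have $2\saw{y/p}\equiv2y/p$ modulo $\Z$.
It follows that $2\sum_{i\in I}r_i=0$ in $\F_p$.
By the choice of $p$, this forces $\sum_{i\in I}r_i=0$ in $\Q$.
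\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Assume that $j^\Delta_{J_i}\neq0$.
By Corollary~\ref{cor:Tensor}, we have $\Omega_i\neq0$, so Proposition~\ref{prop:Proportional} applies to $\Omega=\Omega_i$.
As $r_i=1$, there is an index $i'$ with $r_{i'}<0$.
A second application of Corollary~\ref{cor:Tensor} gives $j^\Delta_{J_{i'}}=-j^\Delta_{J_i}$.
\end{proof}

\subsection{Applications to satellite operators}
\label{sub:Applications}

We conclude by deducing the other statements of the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:Independent}]
If $J$ is a satellite knot, then so is $-J$.
Its pattern is the reversed mirror image of the pattern of $J$, and it has the same winding number and the same polynomial $\Delta_{P(U)}$.

Suppose that a non-trivial linear combination of elements of $\mathcal{S}$ vanishes in $\CC^{\Top}_\Q$.
Write it as a connected sum $J_1\#\cdots\#J_n$ with $n\geq1$, where each summand is $\pm J$ for some $J\in\mathcal{S}$, and all the summands coming from the same $J$ carry the same sign.
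Theorem~\ref{thm:Main} provides an index $i'$ with $j^\Delta_{J_{i'}}=-j^\Delta_{J_1}$.
Since the functions are distinct up to sign, $J_1$ and $J_{i'}$ come from the same element of $\mathcal{S}$.
Thus $J_{i'}=J_1$, and $j^\Delta_{J_1}=0$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Hedden}]
Take $\Delta=\Delta_{P(U)}$.
By~\eqref{eq:Litherland}, for any knot $K$ we have
$$j^\Delta_{P(nK)}(\omega)=n\,j_K(\omega^{|w|}).$$
Let $K=T(2,r)$ with $r$ an odd prime.
The primitive $2r$-th roots of unity are simple roots of $\Delta_K$, so $j_K$ takes the values $\pm1$ on them.
As $\Delta$ has finitely many roots, for all large $r$ there is an $\omega\in S^1$ with $\Delta(\omega)\neq0$ and $j_K(\omega^{|w|})\neq0$.
The functions $j^\Delta_{P(nK)}$, for $n\geq1$, are then non-zero and pairwise distinct up to sign.
By Corollary~\ref{cor:Independent}, the knots $P(nK)$ are linearly independent in $\CC^{\Top}_\Q$.
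In particular, $P(K\#K)$ and $P(K)\#P(K)$ are different in $\CC^{\Top}_\Q$, and hence also in $\CC^{\Top}$ and in $\CC$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Stable}]
Suppose that $P$ induces a homomorphism.
By Theorem~\ref{thm:Hedden}, its winding number $w$ is $0$, $1$ or $-1$.
Let $P_w$ be, respectively, a trivial circle in the solid torus, its core, or its reversed core.
These patterns induce the zero map, the identity and reversal.

We use an observation of Cochran and Harvey~\cite{CochranHarvey}.
The knots $P$ and $P_w$ are homologous in $S^1\times D^2$, so they cobound a smooth connected oriented surface in $S^1\times D^2\times[0,1]$, of genus $g$ say.
Tying the solid torus into a knot $K$ shows that $g_4(P(K)\#-P_w(K))\leq g$ for every $K$.
Since both operators are homomorphisms,
$$g_4\big(n(P(K)\#-P_w(K))\big)=g_4\big(P(nK)\#-P_w(nK)\big)\leq g$$
for all $n\geq1$.
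Hence $P(K)\#-P_w(K)$ has vanishing stable $4$-genus.
\end{proof}

\end{document}
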